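\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\Cu}{C^*_{\mathrm{u}}}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{thmintro}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title{The local lifting property and uniform Roe algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

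\begin{document}

\begin{abstract}
We determine which uniform Roe algebras have Kirchberg's local lifting property (LLP).
For a metric space $X$ with bounded geometry, we prove the equivalence of these statements:
(1) $X$ has property~A;
(2) $\Cu(X)$ has the LLP;
(3) $\Cu(X)$ embeds completely isomorphically into a $C^*$-algebra with the LLP;
(4) the algebraic tensor square of $\Cu(X)$ carries a unique $C^*$-norm.
In particular, a countable group $\Gamma$ is exact if and only if
$\ell^\infty(\Gamma)\rtimes_r\Gamma$ has the LLP.
We also prove that the tensor product of two uniform Roe algebras has a unique $C^*$-norm
if one of the spaces has property~A, and $2^{\mathfrak c}$ of them otherwise.
The proofs combine random graphs of large girth with the paving theorem of
Marcus, Spielman and Srivastava.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Property~A is a coarse form of amenability, due to Yu \cite{Yu}. For a metric space $X$ with
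bounded geometry it can be read off from the uniform Roe algebra: by a theorem of Skandalis,
Tu and Yu \cite{STY}, $X$ has property~A exactly when $\Cu(X)$ is nuclear. For groups this goes
back to Guentner and Kaminker \cite{GK} and Ozawa \cite{Oz00}. It is natural to ask which weaker
properties of $\Cu(X)$ already force property~A. Sako \cite{Sako} proved that exactness does,
and that even local reflexivity does.

Another basic consequence of nuclearity is the \emph{local lifting property} (LLP), introduced
by Kirchberg in \cite{Kir}. He showed that a $C^*$-algebra $\cA$ has the LLP if and only if
\[
 \cA\otimes_{\min}\cL(\ell^2)=\cA\otimes_{\max}\cL(\ell^2)\;.
\]
The LLP implies neither exactness nor local reflexivity, as the full group $C^*$-algebra
$C^*(\mathbb F_2)$ shows. For reduced constructions one might expect it to force amenability.
Kirchberg's work confirms this for the reduced $C^*$-algebras of hyperlinear groups
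(see \cite{Oz04}). For \'etale groupoids, however, the expectation is wrong: an example of Willett
\cite{Wil}, built from a sequence of finite groups, has a non-nuclear reduced $C^*$-algebra with
the LLP (see Remark~\ref{rem:groupoids}). Uniform Roe algebras are reduced groupoid
$C^*$-algebras, and the same sequences of finite groups give spaces without property~A.
This raises the following problem, to which we know of no earlier answer:
\emph{can the uniform Roe algebra of a space without property~A have the LLP?}

The closest earlier result is the theorem of Junge and Pisier \cite{JP} that $\cL(\ell^2)$ fails
the LLP. It rests on sequences of $M$-tuples of unitary matrices $(u^{(n)}_1,\dots,u^{(n)}_M)$
for which
\begin{equation}\label{eq:JP}
 \sup_{n\neq m}\Big\|\sum_{c=1}^M u^{(n)}_c\otimes\ol{u^{(m)}_c}\Big\|
\end{equation}
is much smaller than $M$. Such sequences have been obtained from property~(T), from Ramanujan
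graphs \cite{Val} and from random matrices \cite{HT}. To use the method inside $\Cu(X)$, one needs
matrices that live on $X$ and have uniformly bounded propagation. The known constructions do not
provide these on an arbitrary space without property~A. Such a space may even embed coarsely
into Hilbert space \cite{AGS}, and then it contains no expander.

In this article we construct suitable matrices on every space without property~A. This answers the
question in the negative, and gives several further characterizations.

\begin{thmintro}[cf., Theorem~\ref{thm:main}]\label{intro:1}
For a metric space $X$ with bounded geometry, the following are equivalent:
\begin{enumerate}
\item $X$ has property~A.
\item $\Cu(X)$ has the LLP.
\item $\Cu(X)$ is completely isomorphic to a subspace of a $C^*$-algebra with the LLP.
\item $\Cu(X)/J$ has the LLP for some closed ideal $J$ consisting of ghost operators.
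\item There is only one $C^*$-norm on $\Cu(X)\odot\Cu(X)$.
\item There are a constant $C$ and a countable family of operator spaces such that each
finite-dimensional subspace of $\Cu(X)$ is at cb-distance less than $C$ from a member of the family.
\end{enumerate}
\end{thmintro}

Exact $C^*$-algebras satisfy the last condition, so the theorem also strengthens the exactness part
of Sako's result.

Kirchberg's theorem shows that two non-nuclear $C^*$-algebras, such as $C^*(\mathbb F_2)$ and
$\cL(\ell^2)$, can have a unique $C^*$-norm on their tensor product. Our second result says that this
never happens for two uniform Roe algebras, however unrelated the spaces are. It should be
compared with the continuum of $C^*$-norms on $\cL(\ell^2)\odot\cL(\ell^2)$ found by Ozawa and
Pisier \cite{OP}.

\begin{thmintro}[cf., Theorem~\ref{thm:norms}]\label{intro:2}
Let $X$ and $Y$ be metric spaces with bounded geometry. If one of them has property~A, then
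$\Cu(X)\odot\Cu(Y)$ has a unique $C^*$-norm. Otherwise it has exactly $2^{\mathfrak c}$ of them.
\end{thmintro}

Section~\ref{sec:known} collects the results we need. Among them is a theorem of Elek
\cite{Elek}, by which a space without property~A contains finite sets whose small subsets expand.
In Section~\ref{sec:systems} we place matchings of large girth on these sets, and we estimate their
tensor products with given matrices. Large girth controls all but a tiny proportion of the
eigenvalues of such a tensor product. It does not control the norm, because the finite sets may be
arbitrarily large compared with the girth. The main new step deals with the remaining eigenvalues.
We divide the matchings into groups and conjugate each group by a diagonal unitary. The paving
theorem of \cite{MSS} lets us choose these unitaries so that the exceptional eigenspaces of the
different groups have bounded overlap. In Section~\ref{sec:main} we deduce
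Theorems~\ref{intro:1} and~\ref{intro:2}, following the scheme of \cite{JP}.

\textbf{Conventions:} We write $\cL(\cH)$ for the bounded operators on a Hilbert space $\cH$, $\odot$
for the algebraic tensor product, and $\mathfrak c$ for the cardinality of the continuum. On matrices,
$\Tr$ is the usual trace and $\tr$ the normalized one. An operator $T$ on $\ell^2(F)\otimes\cH$ has
matrix entries $T_{xy}\in\cL(\cH)$, where $x,y\in F$. For $T$ on $\ell^2(F)$, the operator $\ol T$ has
entries $\ol{T_{xy}}$. The projection onto $\ell^2(E)$ is denoted by $P_E$.

\section{Definitions and known results}\label{sec:known}

Here we fix the terminology and state the results from the literature that enter the proofs.
General references are \cite{BO,Pis}.

\subsection{Property A and uniform Roe algebras}

A metric space $(X,d)$ has \emph{bounded geometry} if, for each $R>0$, the cardinalities of the
closed balls $B_R(x)$ are bounded. Such a space is countable. An operator $T$ on $\ell^2(X)$ has
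\emph{propagation} at most $r$ if $T_{xy}=0$ whenever $d(x,y)>r$. The \emph{uniform Roe algebra}
$\Cu(X)$ is the norm closure of the bounded operators of finite propagation. It contains
$\ell^\infty(X)$ and the algebra $\cK$ of compact operators. We call $T$ a \emph{ghost} if for each
$\varepsilon>0$ there is a finite $B\subset X$ with $|T_{xy}|<\varepsilon$ for all $x,y\notin B$.

\begin{definition}
A space $X$ with bounded geometry has \emph{property~A} if for all $R,\varepsilon>0$ there are $S>0$
and probability vectors $\xi_x\in\ell^1(X)$, $x\in X$, such that $\xi_x$ is supported in $B_S(x)$
and $\|\xi_x-\xi_y\|_1\le\varepsilon$ whenever $d(x,y)\le R$.
\end{definition}

\begin{theorem}[{\cite{STY}; see also \cite[Theorem~5.5.7]{BO}}]\label{thm:STY}
A metric space $X$ with bounded geometry has property~A if and only if $\Cu(X)$ is nuclear.
\end{theorem}

\subsection{Expansion of small sets}

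Given $R>0$, we view $X$ as a graph in which $x$ and $y$ are adjacent if $0<d(x,y)\le R$. Let
$\Delta\ge1$ be a bound for its degrees, and let $e(E,E')$ be the number of edges between two
disjoint sets $E$ and $E'$.

\begin{definition}
Let $k\in\N$ and $h>0$. A finite non-empty set $F\subset X$ is \emph{$(k,h)$-expanding}
(at scale $R$) if
\[
 e(E,F\setminus E)\ge h|E|\;,\quad\text{for all } E\subset F \text{ with } |E|\le k\;.
\]
\end{definition}

Such a set has more than $k$ points. The next statement is a form of Elek's theorem that
uniform local amenability, as defined in \cite{BNSWW}, implies property~A. Since \cite{Elek} is
written for graphs, we include the argument. The decomposition into bands is taken from
\cite{Elek,RWZ}.

\begin{proposition}[\cite{Elek}]\label{prop:Elek}
If $X$ has bounded geometry and fails property~A, then there are $R,h>0$ such that $X$
contains a $(k,h)$-expanding set at scale $R$ for every $k$.
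\end{proposition}

\begin{proof}
Assume that the conclusion fails, and fix $R,\eta>0$. Choose integers $m,b\ge2$ with $1/m\le\eta$
and $\Delta/b\le\eta$. Put $h=\eta b^{-m}$, and take $k$ for which no set is $(k,h)$-expanding.
Call $Z\subset F$ a \emph{separator} of a finite set $F$ if all components of $F\setminus Z$ have at
most $k$ points. By repeatedly splitting off a set that violates the expansion inequality, we cut $F$
into pieces of size at most $k$ along at most $h|F|$ edges. Hence $F$ has a separator with at most
$h|F|$ points.

Now let $w\colon F\to(0,\infty)$ be a weight, and call $\lfloor\log_b w(x)\rfloor$ the level of $x$.
We delete points in three rounds.
\begin{itemize}
\item Delete the levels in the lightest residue class modulo $m$. This costs weight at most
$w(F)/m$, and leaves bands of $m-1$ consecutive levels.
\item If an edge joins two bands, the weights of its endpoints differ by a factor of at least $b$.
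Delete the lighter endpoint of each such edge. This costs at most $\Delta w(F)/b$.
\item Within a band the weights differ by a factor of at most $b^m$. From what is left of each band,
delete a separator containing at most a proportion $h$ of its points. This costs at most $hb^mw(F)$.
\end{itemize}
We have found a separator $Z$ with $w(Z)\le3\eta\,w(F)$. By continuity the same is possible for
non-negative weights. The minimax theorem then gives a random separator $Z$ with
$\mathbb P(x\in Z)\le3\eta$ for all $x\in F$.

Let $\xi^F_x$ be the expectation of the uniform probability vector on the component of $x$ in
$F\setminus Z$, where we use $\{x\}$ if $x\in Z$. It is supported in $B_{kR}(x)$, and
$\|\xi^F_x-\xi^F_y\|_1\le12\eta$ for adjacent $x,y\in F$. Let $F$ increase to $X$ and pass to a
pointwise convergent subsequence. Since $R$ and $\eta$ were arbitrary, $X$ has property~A.
\end{proof}

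We will use this in the following spectral form.

\begin{lemma}\label{lem:walk}
If $X$ has bounded geometry and fails property~A, then there are $R>0$ and $0<\kappa<1$ with the
following property. For each $L\in\N$ and each finite $B\subset X$, there are a finite non-empty set
$F\subset X\setminus B$ and a symmetric stochastic matrix $W$ on $F$, of propagation at most $R$,
such that
\[
 (W^\ell)_{xx}\le\kappa^\ell\;,\quad\text{for all } x\in F \text{ and } 1\le\ell\le L\;.
\]
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:Elek} there are $R,h>0$ such that $(k',2h)$-expanding sets exist for all
$k'$. Put $k=(\Delta+1)^L$, and let $F'$ be such a set with $k'\ge k+|B|+\Delta|B|/h$. Among the
sets $E_0\subset F'\setminus B$ that satisfy
\[
 |E_0|\le k'\quad\text{and}\quad e\big(E_0,F'\setminus(B\cup E_0)\big)\le h|E_0|\;,
\]
choose one of maximal size; it may be empty. Then $2h|E_0|\le h|E_0|+\Delta|B|$, so
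$|E_0|\le\Delta|B|/h$. The set $F=F'\setminus(B\cup E_0)$ is therefore non-empty. It is
$(k,h)$-expanding, because a subset violating this could be added to $E_0$.

Let $\Lambda$ be the Laplacian of the graph induced on $F$, and put $W=1-\Lambda/(2\Delta)$. This
matrix is symmetric, stochastic and positive semidefinite. Suppose that $f\in\ell^2(F)$ is supported
on at most $k$ points. Applying expansion to the level sets of $|f|^2$, and then the Cauchy--Schwarz
inequality, we get
\[
 h\|f\|^2\le\sum_{\{x,y\}}\big||f(x)|^2-|f(y)|^2\big|
 \le\langle\Lambda f,f\rangle^{1/2}(2\Delta)^{1/2}\|f\|\;,
\]
where the sum runs over the edges in $F$. So the compression of $W$ to any set of at most $k$ points
has norm at most $\kappa:=1-h^2/(4\Delta^2)$. All walks of length at most $L$ starting at $x$ stay
in one such set, and the estimate follows.
\end{proof}

\subsection{Lifting, completely bounded maps and paving}

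We abbreviate ``unital completely positive'' to u.c.p.

\begin{definition}
A unital $C^*$-algebra $\cA$ has the \emph{local lifting property} if, for every u.c.p.\ map
$\cA\to\cB/J$ into a quotient of a unital $C^*$-algebra, the restriction to any finite-dimensional
operator system in $\cA$ lifts to a u.c.p.\ map into $\cB$. A non-unital $C^*$-algebra has the LLP
if its unitization does.
\end{definition}

\begin{theorem}[{\cite{Kir}; see also \cite[Section~13.2]{BO}}]\label{thm:Kirchberg}
A $C^*$-algebra $\cA$ has the LLP if and only if the minimal and maximal norms agree on
$\cA\odot\cL(\ell^2)$.
\end{theorem}

The \emph{cb-distance} between two finite-dimensional operator spaces is the infimum of
$\|\alpha\|_{cb}\|\alpha^{-1}\|_{cb}$ over the linear isomorphisms $\alpha$ between them. We need the
extension and decomposition theorems of Wittstock.

\begin{theorem}[{\cite[Theorems~8.2 and~8.5]{Pau}}]\label{thm:Wittstock}
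Let $E$ be a subspace of a unital $C^*$-algebra $\cB$. Every completely bounded map
$\psi\colon E\to\cL(\cH)$ is the restriction of a map $\psi_1-\psi_2+i\psi_3-i\psi_4$, where the
$\psi_j\colon\cB\to\cL(\cH)$ are completely positive and have norm at most $\|\psi\|_{cb}$.
\end{theorem}

Recall also that completely positive maps can be tensored with respect to the maximal norm, and
that the norm of the tensor product is the product of the norms \cite[Theorem~3.5.3]{BO}.
Our last ingredient is the result that solved the Kadison--Singer problem.

\begin{theorem}[{\cite[Corollary~1.5]{MSS}}]\label{thm:MSS}
Let $F$ be a finite set, $K\in\N$, and $Q$ a projection on $\ell^2(F)$ with $Q_{xx}\le\delta$ for all
$x$. Then there is a partition $F=A_1\sqcup\dots\sqcup A_K$ with
\[
 \|P_{A_a}QP_{A_a}\|\le\big(K^{-1/2}+\delta^{1/2}\big)^2\;,\quad\text{for } a=1,\dots,K\;.
\]
\end{theorem}

This is the cited corollary for the vectors $Q\delta_x$ in the range of $Q$, together with the
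identity $\|P_AQP_A\|=\|QP_AQ\|$.

\section{Matching systems on spaces without property A}\label{sec:systems}

In this section $X$ is a metric space with bounded geometry that fails property~A. We construct the
matrices that will play the r\^ole of the unitaries in \eqref{eq:JP}, and then estimate their minimal
and maximal tensor norms.

\subsection{Matching systems of large girth}

A \emph{matching} of a set is a family of pairwise disjoint two-point subsets.

\begin{definition}
Let $F\subset X$ be finite and non-empty.
\begin{itemize}
\item[(i)] A \emph{matching system} of size $M$ on $F$ is a tuple $u=(u_1,\dots,u_M)$ of self-adjoint
operators on $\ell^2(F)$ of the following form. There are matchings $E_1,\dots,E_M$ of $F$, no two
with a common edge, such that $|(u_c)_{xy}|=1$ if $\{x,y\}\in E_c$, and $(u_c)_{xy}=0$ otherwise.
We say that the edges in $E_c$ have colour $c$.
\item[(ii)] The \emph{girth} of $u$ is the length of a shortest cycle in the graph
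$E_1\cup\dots\cup E_M$, or $\infty$ if there is none. The \emph{propagation} of $u$ is the largest
propagation of the $u_c$.
\item[(iii)] The system is \emph{dense} if
\[
 \tr(u_1^2)\ge\dots\ge\tr(u_M^2)\quad\text{and}\quad\sum_{c=1}^M\tr(u_c^2)\ge\frac M{16}\;.
\]
\end{itemize}
\end{definition}

Each $u_c$ is a partial isometry, and $\tr(u_c^2)=2|E_c|/|F|$. The matchings do not change if we
replace $u$ by $\ol u$, or if we conjugate each $u_c$ by a diagonal unitary depending on $c$.

The proof of the next lemma uses the deletion method of Erd\H os \cite{Erd}. The idea that
percolation with respect to a kernel of small norm produces tree-like graphs is familiar from the
measurable von Neumann problem \cite{GL,BHI}.

\begin{lemma}\label{lem:girth}
For each $M\in\N$ there is $r>0$ such that, for every $g\ge2$ and every finite $B\subset X$, some finite
subset of $X\setminus B$ carries a dense matching system of size $M$ with propagation at most $r$ and
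girth greater than $g$.
\end{lemma}

\begin{proof}
Take $R$ and $\kappa$ from Lemma~\ref{lem:walk}. Choose $p\in\N$ with $\kappa^p\le1/(4M)$, and put
$r=pR$. Given $g$ and $B$, apply that lemma with $L=pg$ to obtain $F$ and $W$. The matrix $V=W^p$ is
symmetric and stochastic, has propagation at most $r$, and satisfies
$(V^\ell)_{xx}\le(4M)^{-\ell}$ for $1\le\ell\le g$.

For each colour $c$ and each pair $\{x,y\}$ of distinct points of $F$, draw an edge of colour $c$
between $x$ and $y$ with probability $V_{xy}/4$, all choices being independent. This gives a random
multigraph whose expected number of edges is
\[
 \frac M8\sum_{x\in F}(1-V_{xx})\ge\frac{3M|F|}{32}\;.
\]
Call an edge \emph{good} if it meets no other edge of its colour. Given that an edge is present, the
expected number of other edges of its colour that meet it is at most $1/2$. So the expected number
of good edges is at least $3M|F|/64$.

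We count two parallel edges as a cycle of length $2$. The edges of a cycle are distinct, and hence
independent. Thus the expected number of cycles of length at most $g$ is bounded by
\[
 \sum_{\ell=2}^g\Big(\frac M4\Big)^\ell\Tr(V^\ell)\le|F|\sum_{\ell\ge2}16^{-\ell}=\frac{|F|}{240}\;.
\]
For some outcome, the number of good edges therefore exceeds the number of these cycles by at least
$M|F|/32$. Delete one edge from each such cycle, and delete all edges that are not good. What
remains is a simple graph of girth greater than $g$ with at least $M|F|/32$ edges, whose colour
classes are matchings. Their adjacency matrices, listed by decreasing number of edges, form the
required system.
\end{proof}

\subsection{The minimal tensor norm}

We first show that diagonal unitaries can move apart projections with small diagonal. The dimension
$N$ appears in the hypothesis of the lemma but not in its conclusion.

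\begin{lemma}\label{lem:apart}
Let $F$ be a finite set, and let $\Pi_1,\dots,\Pi_K$ be projections on $\ell^2(F)\otimes\C^N$ such that
\[
 \sum_{j=1}^K\Tr\big((\Pi_j)_{xx}\big)\le\frac1{NK^2}\;,\quad\text{for all } x\in F\;.
\]
Then there is a diagonal unitary $D$ on $\ell^2(F)$ with
\[
 \Big\|\sum_{j=1}^K(D^j\otimes1)\,\Pi_j\,(D^{-j}\otimes1)\Big\|\le10\;.
\]
\end{lemma}

\begin{proof}
Consider the positive operator $S=(\mathrm{id}\otimes\Tr)(\sum_j\Pi_j)$ on $\ell^2(F)$. Put
$\eta=1/(NK)$, let $Q$ be the spectral projection of $S$ for $[\eta,\infty)$, and write
$Q^\perp=1-Q$. Since $Q\le S/\eta$, we have $Q_{xx}\le1/K$ for all $x$.

Regard $Y_j=(Q^\perp\otimes1)\Pi_j(Q^\perp\otimes1)$ as a positive $N\times N$ matrix over
$\cL(\ell^2(F))$. The sum of its diagonal entries is at most $Q^\perp SQ^\perp\le\eta$, so each of them
has norm at most $\eta$. The norm of a positive operator matrix is at most the sum of the norms of its
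diagonal entries. Hence $\|Y_j\|\le N\eta=1/K$, and
\begin{equation}\label{eq:dominate}
 \Pi_j\le2(Q\otimes1)\Pi_j(Q\otimes1)+2Y_j\le2\,Q\otimes1+\frac2K\;.
\end{equation}

Theorem~\ref{thm:MSS} gives a partition $F=A_1\sqcup\dots\sqcup A_K$ with
$\|P_{A_a}QP_{A_a}\|\le4/K$. For $D=\sum_ae^{2\pi ia/K}P_{A_a}$ we obtain
\[
 \sum_{j=1}^KD^jQD^{-j}=K\sum_{a=1}^KP_{A_a}QP_{A_a}\le4\;.
\]
Conjugating \eqref{eq:dominate} by $D^j\otimes1$ and summing over $j$ gives the bound $8+2$.
\end{proof}

In the next proposition it is essential that $r$ does not depend on the matrices $a_c$ or on their
size.

\begin{proposition}\label{prop:min}
Let $K\in\N$ and $M=K^3$. There is $r>0$ with the following property. Given self-adjoint contractions
$a_1,\dots,a_M\in M_N(\C)$, an integer $g\ge2$ and a finite set $B\subset X$, some finite subset of
$X\setminus B$ carries a dense matching system $u$ of size $M$, with propagation at most $r$ and girth
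greater than $g$, such that
\[
 \Big\|\sum_{c=1}^Mu_c\otimes a_c\Big\|\le13K^2\;.
\]
\end{proposition}

\begin{proof}
Take $r$ from Lemma~\ref{lem:girth}. Choose $\ell\in\N$ with $KN(2/3)^{2\ell}\le1/(NK^2)$. Let
$(s_1,\dots,s_M)$ be a dense matching system on some $F\subset X\setminus B$, with propagation at most
$r$ and girth greater than $\max\{g,2\ell\}$. Divide the colours into sets $I_1,\dots,I_K$ of size
$K^2$, and put
\[
 T_j=\sum_{c\in I_j}s_c\otimes a_c\;.
\]
This operator is self-adjoint, and $\|T_j\|\le K^2$.

The norm of $(T_j^{2\ell})_{xx}$ is at most the number of closed walks of length $2\ell$ at $x$ with
colours in $I_j$. By the girth condition, the edges of such a walk form a tree. In this tree the walk
makes $\ell$ steps away from $x$ and $\ell$ steps towards $x$. It is determined by the times and the
colours of the steps away from $x$. Therefore
\[
 \|(T_j^{2\ell})_{xx}\|\le4^\ell K^{2\ell}\;.
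\]
Let $\Pi_j$ be the spectral projection of $|T_j|$ for $(3K,\infty)$. From
$\Pi_j\le(T_j/3K)^{2\ell}$ we get $\Tr((\Pi_j)_{xx})\le N(2/3)^{2\ell}$. So Lemma~\ref{lem:apart}
applies and provides a diagonal unitary $D$.

Define $u_c=D^js_cD^{-j}$ for $c\in I_j$. The system $u$ has the same matchings as $s$. Since
$\pm T_j\le3K+K^2\Pi_j$, we conclude that
\[
 \pm\sum_{c=1}^Mu_c\otimes a_c=\pm\sum_{j=1}^K(D^j\otimes1)T_j(D^{-j}\otimes1)\le3K^2+10K^2\;.
 \qedhere
\]
\end{proof}

\subsection{The maximal tensor norm}

Let $G=\langle g_1,\dots,g_M\mid g_1^2=\dots=g_M^2=e\rangle$. Denote its left and right regular
representations by $\lambda$ and $\rho$, so that $\lambda(G)''=\rho(G)'$. We show that any sequence of
matching systems with growing girth is correlated with the generators of $G$. This will let us
compare systems that come from different spaces.

\begin{proposition}\label{prop:ucp}
Let $u^{(n)}$, $n\in\N$, be dense matching systems of size $M$ on pairwise disjoint sets $F_n\subset X$,
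with girth tending to infinity. Put $u_c=\bigoplus_nu^{(n)}_c$, extended by zero to $\ell^2(X)$. Then
there are a u.c.p.\ map $\Psi\colon\cL(\ell^2(X))\to\lambda(G)''$, vanishing on ghosts, and numbers
$t_1\ge\dots\ge t_M\ge0$ such that
\[
 \sum_{c=1}^Mt_c\ge\frac M{16}\quad\text{and}\quad\Psi(u_c)=t_c\,\lambda(g_c)\;,\quad\text{for all } c\;.
\]
\end{proposition}

\begin{proof}
For a reduced word $\gamma=g_{c_1}\cdots g_{c_\ell}$ put
$u^{(n)}_\gamma=u^{(n)}_{c_1}\cdots u^{(n)}_{c_\ell}$, and put $u^{(n)}_e=1$. The function
$\gamma\mapsto u^{(n)}_\gamma$ is the compression of a unitary representation $U^{(n)}$ of $G$. This is
an instance of a theorem of Bo\.zejko \cite{Boz}, and can be seen as follows. Take copies $\cH_\gamma$,
$\gamma\in G$, of $\ell^2(F_n)$, and write $v=u^{(n)}_c$. Let $g_c$ act on $\cH_e\oplus\cH_{g_c}$ by the
self-adjoint unitary
\[
 \begin{pmatrix} v&1-v^2\\ 1-v^2&-v\end{pmatrix},
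\]
and let it interchange $\cH_\gamma$ and $\cH_{g_c\gamma}$ for $\gamma\notin\{e,g_c\}$. When the letters
of a reduced word are applied in turn, a component that has left $\cH_e$ never returns. So the
compression to $\cH_e$ is as claimed.

Fix a free ultrafilter $\omega$ on $\N$. For $T\in\cL(\ell^2(X))$, let $T_{(n)}$ be its compression to
$\ell^2(F_n)$, and define a matrix $\Psi(T)$ indexed by $G$ through
\[
 \langle\Psi(T)\delta_\beta,\delta_\alpha\rangle
 =\lim_{n\to\omega}\tr\big(T_{(n)}\,u^{(n)}_{\beta\alpha^{-1}}\big)\;,\quad\alpha,\beta\in G\;.
\]
A non-zero entry of $u^{(n)}_\gamma$ corresponds to a non-backtracking walk whose colours spell $\gamma$.
Suppose that the girth exceeds the length of $\gamma$ by more than one. Then such a walk is closed
only if $\gamma=e$, and its endpoints are joined by an edge of colour $c$ only if $\gamma=g_c$. It
follows that $\Psi(1)=1$ and $\Psi(u_c)=t_c\lambda(g_c)$, where
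$t_c=\lim_\omega\tr\big((u^{(n)}_c)^2\big)$. The inequalities for the $t_c$ hold because the systems
are dense.

Let $(T^{ij})_{i,j}$ be a positive matrix over $\cL(\ell^2(X))$, and let $\xi_i$ be finitely supported
functions on $G$. Denote by $b^{(n)}_{ji}$ the compression of $U^{(n)}(\xi_j)U^{(n)}(\xi_i)^*$ to
$\cH_e$. The matrix $(b^{(n)}_{ji})_{j,i}$ is positive, and so
\[
 \sum_{i,j}\langle\Psi(T^{ij})\xi_j,\xi_i\rangle
 =\lim_{n\to\omega}\sum_{i,j}\tr\big(T^{ij}_{(n)}\,b^{(n)}_{ji}\big)\ge0\;.
\]
In particular, $0\le\Psi(T)\le\|T\|$ as quadratic forms when $T\ge0$. Hence $\Psi$ is a u.c.p.\ map into
$\cL(\ell^2(G))$. The entries of $\Psi(T)$ depend only on $\beta\alpha^{-1}$, so $\Psi(T)\in\rho(G)'$.

Finally, each column of $u^{(n)}_\gamma$ has at most one non-zero entry, which has modulus one. Thus
$|\tr(T_{(n)}u^{(n)}_\gamma)|\le\max_{x,y\in F_n}|T_{xy}|$. If $T$ is a ghost, this tends to zero,
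because the $F_n$ are disjoint.
\end{proof}

\section{The local lifting property for uniform Roe algebras}\label{sec:main}

We now combine the two estimates. It is convenient to treat two spaces at once; they are allowed to
coincide.

\begin{proposition}\label{prop:gap}
Let $X$ and $Y$ be metric spaces with bounded geometry that fail property~A. Let $K\in\N$ and $M=K^3$.
There are operators $v_1,\dots,v_M\in\Cu(Y)$ and dense matching systems $u^{(n)}$ of size $M$ on sets
$F_n\subset X$, with uniformly bounded propagation, that satisfy the following. For an infinite set
$S\subset\N$, put
\[
 u^S_c=\bigoplus_{n\in S}u^{(n)}_c\in\Cu(X)\quad\text{and}\quad z_S=\sum_{c=1}^Mu^S_c\otimes v_c\;.
\]
\begin{itemize}
\item[(i)] If $n\ne m$, then $d(F_n,F_m)>\max\{n,m\}$ and
$\big\|\sum_cu^{(n)}_c\otimes\ol{u^{(m)}_c}\big\|\le13K^2$.
\item[(ii)] The element $z_S$ is self-adjoint, and $\|z_S\|_{\min}\le13K^2$.
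\item[(iii)] There are u.c.p.\ maps $\Psi$ on $\cL(\ell^2(X))$ and $\Psi'$ on $\cL(\ell^2(Y))$, with
commuting ranges in $\cL(\ell^2(G))$, such that $\Psi$ vanishes on ghosts and
\[
 \Big\|\sum_{c=1}^M\Psi(u^S_c)\Psi'(v_c)\Big\|\ge\frac{K^3}{256}\;.
\]
In particular, $z_S$ has norm at least $K^3/256$ in $\cL(\ell^2(X))\otimes_{\max}\cL(\ell^2(Y))$.
\end{itemize}
\end{proposition}

\begin{proof}
We choose dense matching systems $u^{(1)},w^{(1)},u^{(2)},w^{(2)},\dots$ in this order, the $u^{(n)}$ in
$X$ and the $w^{(n)}$ in $Y$. At each step we apply Proposition~\ref{prop:min}, taking for $a_c$ the
direct sum of the complex conjugates of the $c$-th members of all earlier systems ($a_c=0$ at the
first step). For $u^{(n)}$ and $w^{(n)}$ we take $g=n+1$, and we let $B$ be the closed $n$-neighbourhood
of the sets used before in the same space. Then any two different systems $u,w$ of the list satisfy
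\begin{equation}\label{eq:pair}
 \Big\|\sum_cu_c\otimes\ol{w_c}\Big\|\le13K^2\;.
\end{equation}
The order of $u$ and $w$ does not matter here, as one sees by flipping the tensor factors and taking
complex conjugates. This proves (i).

Put $v_c=\bigoplus_m\ol{w^{(m)}_c}$. On $\ell^2(X)\otimes\ell^2(Y)$, the operator $z_S$ is a direct sum
of zero and of operators of the form appearing in \eqref{eq:pair}. This gives (ii).

Apply Proposition~\ref{prop:ucp} to $(u^{(n)})_{n\in S}$ to obtain $\Psi$ and $(t_c)$. Apply it also to
$(\ol{w^{(m)}})_m$, and conjugate the resulting map by the unitary
$\delta_\gamma\mapsto\delta_{\gamma^{-1}}$. We obtain a u.c.p.\ map $\Psi'$ into $\rho(G)''$ with
$\Psi'(v_c)=t'_c\,\rho(g_c)$. We have $\lambda(g_c)\rho(g_c)\delta_e=\delta_e$, and both $(t_c)$ and
$(t'_c)$ are non-increasing. Hence Chebyshev's sum inequality gives
\[
 \Big\langle\sum_c\Psi(u^S_c)\Psi'(v_c)\delta_e,\delta_e\Big\rangle=\sum_ct_ct'_c
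 \ge\frac1M\Big(\frac M{16}\Big)^2=\frac{K^3}{256}\;.
\]
Two u.c.p.\ maps with commuting ranges define a contraction on the maximal tensor product, which
yields the last assertion.
\end{proof}

We can now prove the main result.

\begin{theorem}\label{thm:main}
For a metric space $X$ with bounded geometry, the following are equivalent:
\begin{enumerate}
\item\label{m:A} $X$ has property~A.
\item\label{m:LLP} $\Cu(X)$ has the LLP.
\item\label{m:sub} $\Cu(X)$ is completely isomorphic to a subspace of a $C^*$-algebra with the LLP.
\item\label{m:ghost} $\Cu(X)/J$ has the LLP for some closed ideal $J$ consisting of ghosts.
\item\label{m:square} There is only one $C^*$-norm on $\Cu(X)\odot\Cu(X)$.
\item\label{m:sep} There are a constant $C$ and a countable family of operator spaces such that each
finite-dimensional subspace of $\Cu(X)$ is at cb-distance less than $C$ from a member of the family.
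\end{enumerate}
\end{theorem}

\begin{proof}
If \eqref{m:A} holds, then $\Cu(X)$ is nuclear by Theorem~\ref{thm:STY}. This gives \eqref{m:square},
and also \eqref{m:LLP} by Theorem~\ref{thm:Kirchberg}. Clearly \eqref{m:LLP} implies \eqref{m:sub}, and
it implies \eqref{m:ghost} with $J=0$. A finite-dimensional subspace of a nuclear $C^*$-algebra is at
cb-distance arbitrarily close to $1$ from subspaces of matrix algebras \cite[Chapter~17]{Pis}. After a
small perturbation, these are spanned by matrices with entries in $\mathbb Q+i\mathbb Q$. So
\eqref{m:sep} holds with $C=2$.

For the remaining implications we assume that $X$ fails property~A and derive a contradiction from each
of \eqref{m:sub}--\eqref{m:sep}. We use Proposition~\ref{prop:gap} with $Y=X$ and an arbitrary $K$. Write
$z=z_\N$ and $\cL=\cL(\ell^2(X))$. Since $X$ is countably infinite, $\cL\cong\cL(\ell^2)$.

\eqref{m:sub} $\Rightarrow$ \eqref{m:A}: Let $\theta$ be a complete isomorphism of $\Cu(X)$ onto a
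subspace of a $C^*$-algebra $\cB$ with the LLP. We may assume that $\cB$ is unital. By
Theorem~\ref{thm:Wittstock}, $\theta^{-1}$ extends to a map $\psi\colon\cB\to\cL$ such that
$\psi\otimes\mathrm{id}\colon\cB\otimes_{\max}\cL\to\cL\otimes_{\max}\cL$ has norm at most
$4\|\theta^{-1}\|_{cb}$. Using Theorem~\ref{thm:Kirchberg}, we find
\begin{align*}
 \frac{K^3}{256}\le\|z\|_{\cL\otimes_{\max}\cL}
 &\le4\|\theta^{-1}\|_{cb}\,\|(\theta\otimes\mathrm{id})(z)\|_{\cB\otimes_{\max}\cL}\\
 &=4\|\theta^{-1}\|_{cb}\,\|(\theta\otimes\mathrm{id})(z)\|_{\cB\otimes_{\min}\cL}
 \le52\,\|\theta^{-1}\|_{cb}\|\theta\|_{cb}\,K^2\;.
\end{align*}
This is false for large $K$.

\eqref{m:ghost} $\Rightarrow$ \eqref{m:A}: The restriction of $\Psi$ to $\Cu(X)$ induces a u.c.p.\ map on
$\Cu(X)/J$. So the image of $z$ in $(\Cu(X)/J)\odot\cL$ has maximal norm at least $K^3/256$. Its minimal
norm is at most $13K^2$. For large $K$ this contradicts Theorem~\ref{thm:Kirchberg}.

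\eqref{m:square} $\Rightarrow$ \eqref{m:A}: The element $z$ lies in $\Cu(X)\odot\Cu(X)$. Its maximal norm
there is at least $K^3/256$, and its minimal norm is at most $13K^2$. The two norms differ for large $K$.

\eqref{m:sep} $\Rightarrow$ \eqref{m:A}: Let $\mathcal S$ be a family of $\mathfrak c$ infinite subsets of
$\N$ with pairwise finite intersections. For $S\in\mathcal S$, let $E_S$ be the span of
$u^S_1,\dots,u^S_M$. There is a finite-dimensional operator space $E$ such that, for uncountably many
$S$, we have an isomorphism $\alpha_S\colon E_S\to E$ with $\|\alpha_S\|_{cb}\le1$ and
$\|\alpha_S^{-1}\|_{cb}\le C$. Since $E^M$ is separable, two of these sets $S\ne S'$ satisfy
\[
 \sum_c\|\alpha_S(u^S_c)-\alpha_{S'}(u^{S'}_c)\|\le\frac1C\;.
\]
The map $\beta=\alpha_{S'}^{-1}\alpha_S$ then has $\|\beta\|_{cb}\le C$ and
$\sum_c\|\beta(u^S_c)-u^{S'}_c\|\le1$. Pick $n\in S'\setminus S$. By Proposition~\ref{prop:gap}~(i),
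\[
 \Big\|\sum_cu^{S'}_c\otimes\ol{u^{(n)}_c}\Big\|
 \le1+C\,\Big\|\sum_cu^S_c\otimes\ol{u^{(n)}_c}\Big\|\le1+13CK^2\;.
\]
On the other hand, the vector state of $|F_n|^{-1/2}\sum_{x\in F_n}\delta_x\otimes\delta_x$ takes the value
$\sum_c\tr\big((u^{(n)}_c)^2\big)\ge K^3/16$ on the operator on the left. This is again impossible for
large $K$.
\end{proof}

By \eqref{m:sub}, if $X$ fails property~A, then no $C^*$-algebra containing $\Cu(X)$ has the LLP. This
applies, for instance, to the algebra of quasi-local operators on $\ell^2(X)$. By \eqref{m:ghost}, the
corona $\Cu(X)/\cK$ fails the LLP as well.

Give a countable group $\Gamma$ a proper invariant metric. Then
$\Cu(\Gamma)\cong\ell^\infty(\Gamma)\rtimes_r\Gamma$, and property~A is equivalent to exactness of
$\Gamma$ \cite{GK,Oz00}. We obtain the following special case.

\begin{corollary}
A countable group $\Gamma$ is exact if and only if $\ell^\infty(\Gamma)\rtimes_r\Gamma$ has the LLP.
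\end{corollary}

\begin{remark}\label{rem:groupoids}
Theorem~\ref{thm:main} does not extend to all \'etale groupoids. Willett \cite{Wil} constructed a bundle
of groups whose reduced $C^*$-algebra $\cA$ equals its maximal one and fits into an exact sequence
\[
 0\to I\to\cA\to C^*(\mathbb F_2)\to0\;,
\]
where $I$ is a direct sum of finite-dimensional algebras. The algebra $\cA$ is not nuclear, since its
quotient is not. Consider an element of the kernel of
$\cA\otimes_{\max}\cL(\ell^2)\to\cA\otimes_{\min}\cL(\ell^2)$. As $C^*(\mathbb F_2)$ has the LLP, it maps to
zero in $C^*(\mathbb F_2)\otimes_{\max}\cL(\ell^2)$. So it lies in $I\otimes_{\max}\cL(\ell^2)$, and it
vanishes because $I$ is nuclear. Thus $\cA$ has the LLP. What our proof uses about $\Cu(X)$ is that the
matchings and the diagonal unitaries can be chosen independently on each $F_n$.
\end{remark}

\subsection{The $C^*$-norms on tensor products of uniform Roe algebras}

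The sets $F_n$ in Proposition~\ref{prop:gap} move away from each other. This allows us to localize the
difference between the two tensor norms, and so to count all $C^*$-norms.

\begin{theorem}\label{thm:norms}
Let $X$ and $Y$ be metric spaces with bounded geometry.
\begin{itemize}
\item[(i)] If $X$ or $Y$ has property~A, then $\Cu(X)\odot\Cu(Y)$ has a unique $C^*$-norm.
\item[(ii)] If neither has property~A, and $\cB$ is a $C^*$-algebra with
$\Cu(Y)\subset\cB\subset\cL(\ell^2(Y))$, then $\Cu(X)\odot\cB$ has exactly $2^{\mathfrak c}$ $C^*$-norms.
\end{itemize}
\end{theorem}

\begin{proof}
(i) This follows from Theorem~\ref{thm:STY}.

(ii) Put $\cA=\Cu(X)$. The set $\cA\odot\cB$ has cardinality $\mathfrak c$, so it carries at most
$2^{\mathfrak c}$ norms. Let $\cJ$ be the kernel of $\cA\otimes_{\max}\cB\to\cA\otimes_{\min}\cB$. For
each closed ideal contained in $\cJ$, the quotient norm is a $C^*$-norm on $\cA\odot\cB$. By density,
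this norm determines the ideal. It therefore suffices to find $2^{\mathfrak c}$ such ideals.

Apply Proposition~\ref{prop:gap} with $K>13\cdot256$. Let $\mathcal S$ be a family of $\mathfrak c$
infinite subsets of $\N$ with pairwise finite intersections. For $S\in\mathcal S$, define
\[
 y_S=f(z_S)\in\cA\otimes_{\max}\cB\;,\quad\text{where } f(t)=\max\{|t|-13K^2,0\}\;.
\]
By parts (ii) and (iii) of that proposition, $y_S$ is a non-zero positive element of $\cJ$. Let
$p_S\in\cA$ be the projection onto $\ell^2(\bigcup_{n\in S}F_n)$. Since $f(0)=0$, we have
$y_S=(p_S\otimes1)\,y_S\,(p_S\otimes1)$.

Let $S\ne S'$ belong to $\mathcal S$. For each $r$, only finitely many pairs $(n,m)\in S\times S'$
satisfy $d(F_n,F_m)\le r$. Hence $p_S\,\cA\,p_{S'}\subset\cK$. For any $b\in\cA\otimes_{\max}\cB$, the
product $y_S\,b\,y_{S'}$ thus lies both in $\cJ$ and in the closure of $\cK\odot\cB$. Since $\cK$ is
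nuclear, these two ideals intersect trivially, and so $y_S\,b\,y_{S'}=0$.

For $\mathcal T\subset\mathcal S$, let $\cJ_{\mathcal T}\subset\cJ$ be the closed ideal generated by
$\{y_S:S\in\mathcal T\}$. If $S\notin\mathcal T$, then $y_S$ annihilates $\cJ_{\mathcal T}$. As
$y_S^2\ne0$, it does not belong to $\cJ_{\mathcal T}$. So the $2^{\mathfrak c}$ ideals $\cJ_{\mathcal T}$
are distinct.
\end{proof}

Our upper estimates are estimates of operator norms on $\ell^2(X)\otimes\ell^2(Y)$. They do not apply
to the maximal $C^*$-completion $C^*_{\mathrm{u,max}}(X)$ of the operators of finite propagation, and we
end with the corresponding question for that algebra.

\begin{problem}
For which metric spaces $X$ with bounded geometry does $C^*_{\mathrm{u,max}}(X)$ have the LLP?
\end{problem}

\end{document}
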